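# The three-dimensional Ising crystal has flat facets and no hairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the low-temperature nearest-neighbour Ising model in a box with minus boundary conditions and exactly prescribed magnetization. In every dimension $d\ge3$ we prove that there is a single contour of more than logarithmic size, and that it converges to the Wulff shape in the Hausdorff distance. For $d=3$ we prove that this contour has six microscopic facets. Each lies in one lattice plane, covers a fraction $1-\Theta(\beta^{-2})$ of the corresponding face of the circumscribed cube, and carries no extra monolayer. This establishes the Hausdorff-convergence and facet conjectures of Ferrari and Shlosman for the Ising droplet.

## 1. Introduction

### The model

Let $\Lambda=\{1,\dots,N\}^d$ and $\bar\Lambda=[\frac12,N+\frac12]^d$. We identify a configuration with its set $A\subset\Lambda$ of plus spins; all spins outside $\Lambda$ are minus. Let $\partial A$ be the set of closed unit plaquettes separating $A$ from $\mathbb Z^d\setminus A$. Its connected components are the *contours*. Set
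$$\mu(A)\propto e^{-\beta|\partial A|},\qquad P_n=\mu(\,\cdot\mid |A|=n),\qquad F(n)=\log\mu(|A|=n).$$
Thus $\beta$ is twice the usual inverse temperature. Let $m^*$ be the spontaneous magnetization and $\rho=(1-m^*)/2$.

For a unit vector $\nu$, the surface tension is $\tau(\nu)=-\lim_{R\to\infty} S_R^{-1}\log(Z_R^\nu/Z_R^-)$. Here $Z^\nu_R$ and $Z^-_R$ are the partition functions in $[-R,R]^d$ with boundary conditions $\operatorname{sign}(x\cdot\nu)$ and minus, and $S_R$ is the area of $\nu^\perp\cap[-R,R]^d$. Extend $\tau$ homogeneously. The Wulff shape is $W=\{x:x\cdot\nu\le\tau(\nu)\ \forall\nu\}$. Let $2\tau_0$ be its width along a coordinate axis.

Fix $0<\lambda<|W|/(2\tau_0)^d$. A sequence $n=n_N$ has *type $\lambda$* if $n/N^d\to\rho+m^*\lambda$. Put
$$\kappa=N(\lambda/|W|)^{1/d},\qquad L=2\tau_0\kappa .$$
Then $\kappa W$ has volume $\lambda N^d$ and width $L$. The condition on $\lambda$ says that $L/N<1$. "With high probability" (w.h.p.) means with $P_n$-probability tending to one as $N\to\infty$.

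### Previous results

For $d=2$, uniqueness of the large contour and its Hausdorff convergence are due to Dobrushin, Kotecký and Shlosman [DKS], and up to the critical temperature to Ioffe and Schonmann [ISc]. For $d\ge3$, Bodineau [B] and Cerf and Pisztora [CP] proved that the locally averaged magnetization converges to the Wulff profile in $L^1$; see also [BIV]. Bodineau and Ioffe [BI] obtained Hausdorff stability on a coarse-grained scale. Hausdorff convergence of the contour itself requires the exclusion of long thin hairs. It was suggested in [DKS] and conjectured by Ferrari and Shlosman [FS, §2.3].

At low temperature the macroscopic shape $W\subset\mathbb R^3$ has facets [M] and rounded corners [CK]. Shlosman [S, §3.4] conjectured that the random contour also has facets. Bodineau, Schonmann and Shlosman [BSS] observed that this fails at zero temperature and expected one facet to carry an extra monolayer. They proved the existence of a facet, up to such a monolayer, in the SOS approximation; see also [ISh]. For the Ising model even the existence of microscopic facets was open [IV]. Ferrari and Shlosman conjectured that the facets exist, that the next layer is very small, and that the facet boundary has Airy$_2$ fluctuations.

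Much more is known for Ising interfaces imposed by boundary conditions without a volume constraint: rigidity of flat interfaces [D, GL] and, recently, Gaussian fluctuations of tilted ones [LL].

### Results

**Theorem 1.** *Let $d\ge3$ and $\beta\ge\beta_0(d)$, and let $n$ have type $\lambda$. There is $K=K(d,\beta,\lambda)$ such that w.h.p. exactly one contour $\Gamma$ has at least $K\log N$ plaquettes. Moreover,*
$$N^{-1}\min_{x\in\mathbb R^d}d_{\rm Hausdorff}\big(\Gamma,\ x+\kappa\,\partial W\big)\to0\quad\text{in }P_n\text{-probability.}$$

**Theorem 2.** *Let $d=3$. There are absolute constants $\beta_0,c,C>0$ such that the following holds for $\beta\ge\beta_0$ and $n$ of type $\lambda$, with $K=K(\beta,\lambda)$. With high probability, for each of the six directions $e=\pm e_i$ there is a plane $\Pi=\{x\cdot e=z+\frac12\}$, $z\in\mathbb Z$, such that:*

**(a)** *The number of plaquettes of $\Gamma$ lying in $\Pi$ is between $(1-C\beta^{-2})L^2$ and $(1-c\beta^{-2})L^2$.*

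**(b)** *The set $\Gamma\cap\{x\cdot e>z+\frac12\}$ has area at most $e^{-c\beta}L^2$ and lies within distance $K\log N$ of $\Pi$. Each of its components has area at most $K\log^3N$.*

Theorem 2 holds for every sequence $n$ of type $\lambda$, so no choice of the particle number produces a monolayer. It gives parts (i) and (ii) of Shlosman's conjecture [BSS, Conjecture 1], with minus in place of periodic boundary conditions. We do not identify the exact limiting outline of the facet, which is part (iii) of that conjecture. We also do not prove the Airy$_2$ conjecture, or treat the variant in [FS] with Dobrushin boundary conditions.

### Method

A Peierls map changes the particle number, so everything depends on the increments of $F$. In Section 3 we show that $F$ is $O(1/N)$-Lipschitz up to a logarithmic error. Theorem 1 then follows from a discrete version of De Giorgi's density estimate, related to the minimal-section arguments of [B, BI].

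Facets need a sharp bound, because removing a full layer is neutral to leading order. We remove the top layer by a reflection that preserves the entropy of its small excitations. This combines van Beijeren's folding [vB] with cluster flips in the spirit of [ES, Sh]. We then insert a layer at the equator. Both moves are almost neutral, but their volumes differ by order $L^2/\beta^2$ because the corners are rounded. The volume can therefore be adjusted in steps much smaller than a layer, and this excludes monolayers.

## 2. Preliminaries

Constants $c,C$ depend only on $d$. Constants $K$ may also depend on $\beta$ and, locally uniformly, on $\lambda$. The symbol $\varepsilon$ denotes a positive quantity at most $Ce^{-c\beta}$, so that $\beta^3\varepsilon$, for instance, is again an $\varepsilon$. All of these may change from line to line. We take $\beta$ large and then $N$ large. A statement proved for all sequences of type $\lambda$ holds uniformly on windows of width $o(N^d)$. Union bounds over polynomially many parameters cost a factor $N^K$.

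Two sites are *$*$-adjacent* if their closed unit cubes meet. For finite $U$, let $\hat U$ be $U$ together with the finite nearest-neighbour components of its complement. We use the following standard facts.

- If $U$ is $*$-connected, then $\partial\hat U$ is connected.
- $|\partial U|\ge|U|^{(d-1)/d}$.
- At most $C^\ell$ connected sets of $\ell$ plaquettes contain a given plaquette.
- Each contour $\gamma$ equals $\partial V(\gamma)$ for a unique finite set $V(\gamma)$. Each family of disjoint contours in $\bar\Lambda$ is the boundary of a unique $A\subset\Lambda$.
- Given contours are all present with $\mu$-probability at most $\prod e^{-\beta|\gamma|}$.

We write $\hat\gamma$ for the set of sites surrounded by $\gamma$. Apart from the cluster expansion, our only substantial input is the $L^1$ theory, in the following form.

**Theorem A** ([B, CP]). *Let $n$ have type $\lambda$, and let $\psi(\lambda)=d|W|^{1/d}\lambda^{(d-1)/d}$. Then $\log\mu(|A|\ge n)=-(\psi(\lambda)+o(1))N^{d-1}$. For every $\delta>0$ there is $c_\delta>0$ such that, with $\mu(\cdot\mid|A|\ge n)$-probability at least $1-e^{-c_\delta N^{d-1}}$, some translate $\Omega\subset\bar\Lambda$ of $\kappa W$ satisfies*
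$$\big||A\cap Q|-\rho|Q|-m^*|\Omega\cap Q|\big|\le\delta N^d\quad\text{for all boxes }Q\subset\Lambda.\tag{1}$$

Let $s=N^{1/(4d)}$. A contour is *short* if its sup-norm diameter is at most $s$, and *long* otherwise. Let $B=B(A)\subset\Lambda$ be the set whose boundary is the union of the long contours of $A$.

**Lemma 2.1.** *We have $F(n)=-(\psi(\lambda)+o(1))N^{d-1}$. With high probability there is $\Omega$ satisfying (1) with $\delta=o(1)$, and*
$$|\partial B|\le KN^{d-1},\qquad |B\triangle\Omega|=o(N^d).\tag{2}$$

*Proof.* Suppose $|A|\ge n$ and (1) holds. Then $|A|\le n+2\delta N^d$. Take a cube in $\Omega$ of volume about $20\delta N^d$ and flip its spins one at a time in lexicographic order. By (1), the particle number passes through $n$. At that moment the flipped set is one of polynomially many sets, and its boundary has size at most $C\delta^{(d-1)/d}N^{d-1}$. Letting $\delta\to0$ gives the asymptotics of $F$. The exponential bound in Theorem A then transfers (1) to $P_n$.

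The Peierls bound gives $\mu(e^{|\partial B|})\le\prod_{\gamma\text{ long}}(1+e^{-(\beta-1)|\gamma|})\le2$, and hence the first part of (2).

For the second part, let $Q$ be a cube of side $\delta N$, and let $X=\sum|\hat\gamma|$, summed over the short contours of $A$ with $\hat\gamma\cap Q\ne\emptyset$. Since $|\hat\gamma|\le s|\gamma|$, the Peierls bound gives $\mu(e^{X/s})\le e^{\varepsilon|Q|/s}$. As $N^d/s\gg N^{d-1}$, w.h.p. $|(A\triangle B)\cap Q|\le X\le|Q|/10$ for all such $Q$. So $B$ occupies most of each such cube inside $\Omega$, and less than half of each one outside. The minority part of $Q$ has volume at most $C\delta N|\partial B\cap Q|$ by the discrete Poincaré inequality. Summing over a tiling gives $|B\triangle\Omega|\le K\delta N^d$. ∎

## 3. Changing the particle number

Let $O$ be a box in $\Lambda$ or a slab $\mathbb Z^{d-1}\times I$. Let $e=\pm e_d$, with $(\Lambda+e)\cap O=\Lambda\cap O$. The corresponding *shift* of $B$ is
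$$B'=(B\setminus O)\cup((B+e)\cap O).$$
Its parameters are
$$w=|B'|-|B|,\qquad E=|\partial B'|-|\partial B|,\qquad J=\sum_{f\in\partial B}e^{-\operatorname{dist}_\infty(f,\partial O)}.$$
A shift in a slab duplicates one horizontal layer and deletes another. We call it a *stretching* if $B$ is empty in the deleted layer and in the two adjacent layers.

**Lemma 3.1.** *There is $C_1=C_1(d)$ with the following property. Let $w_1,w_2,T$ be deterministic. Suppose that with $P_n$-probability at least $1/2$ the set $B$ admits a shift with*
$$J\le KN^{d-2},\qquad w\in[w_1,w_2],\qquad\beta E+C_1J\le T .$$
*Then some integer $v$ within $o(N^{d-1})$ of $[m^*w_1,m^*w_2]$ satisfies*
$$F(n+v)\ge F(n)-T-o(N^{d-2}).$$
*If the shifts are stretchings, $C_1$ can be replaced by $\varepsilon$.*

*Proof.* **Step 1: expansion.** Let $Z(B,k)$ be the sum of $e^{-\beta|\partial A|}$ over all $A$ with $B(A)=B$ and $|A|=k$. For real $|t|\le s^{-d}$ let $f_B(t)=\log\sum_kZ(B,k)e^{tk}$. For a short contour $\gamma$ define
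$$\xi_t(\gamma)=e^{-\beta|\gamma|}\,\frac{\sum_Ue^{-\beta|\partial U|+t|U\triangle V(\gamma)|}}{\sum_Ue^{-\beta|\partial U|+t|U|}},$$
where $U$ runs over finite sets whose contours are disjoint from $\gamma$ and surrounded by it.

A short contour cannot surround a long one. Induction on outermost contours therefore shows that $\exp(f_B(t)+\beta|\partial B|-t|B|)$ is the partition function of a gas of disjoint short contours in $\bar\Lambda\setminus\partial B$. The weights are $\xi_t$ outside $B$ and $\xi_{-t}$ inside $B$. The ratio in $\xi_t$ is at most $e$, and its first two logarithmic derivatives are bounded by $C|\hat\gamma|^2$. So the cluster expansion [KP] converges. Its translation-invariant cluster weights satisfy
$$\sum_{X\ni f}e^{\|X\|}\,|\partial_t^j\varphi_t(X)|\le\varepsilon\qquad(j=0,1,2)\tag{3}$$
for each plaquette $f$, where $\|X\|$ is the total size of the cluster $X$.

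Choose, covariantly under translations, a site $y(X)$ adjacent to $X$. Put $\pi(t)=\sum_{y(X)=0}\varphi_t(X)$ and $b(t)=t+\pi(-t)-\pi(t)$. Then
$$f_B(t)=f_\emptyset(t)-\beta|\partial B|+b(t)|B|-R_B(t),\tag{4}$$
where
$$R_B(t)=\sum_{X\cap\partial B\ne\emptyset}\Big[1_{X\subset\bar\Lambda}\,\varphi_t(X)+1_{y(X)\in B}\big(\varphi_{-t}(X)-\varphi_t(X)\big)\Big].$$
We have $b(0)=0$, $\pi'(0)=\rho+o(1)$ and $b'(0)=m^*+o(1)$. Single-site contours dominate $\pi''$, so $\pi''(t)\asymp e^{-2d\beta}$. Consequently $N^d/K\le f_B''\le KN^d$ whenever $|\partial B|=O(N^{d-1})$.

**Step 2: effect of a shift.** Delete the short contours of $B'$ and call the result $B''$. Let $D$ be the deleted area. Every plaquette of $\partial B'$ is within distance 2 of $\partial B$, and every deleted contour comes within distance 3 of $\partial O$. So at most $CJ$ contours are deleted. Hence $D$ and $|B'\triangle B''|$ are at most $CJs^d=o(N^{d-1})$.

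The formula for $R_B$ makes sense for every subset of $\Lambda$. In $R_{B'}-R_B$, the clusters far from $\partial O$ cancel in pairs. In $R_{B''}-R_{B'}$, only clusters meeting a deleted contour remain. By (3), $|\partial_t^j(R_{B''}-R_B)|\le\varepsilon(J+D)$. Thus $g=f_{B''}-f_B$ satisfies
$$g(0)\ge-\beta E-\varepsilon J+\tfrac\beta2D,\qquad g'=m^*w+o(N^{d-1}),\qquad|g''|\le KN^{d-1}.\tag{5}$$

**Step 3: the constraint.** Consider only sets $B$ satisfying (2). For these, $f_B'(0)=n+o(N^d)$. Write $Z(n)=\sum_BZ(B,n)$, with the sum over all $B$. Chebyshev's inequality and Lemma 2.1 give
$$\sum_{B\text{ satisfying }(2)}e^{f_B(0)}\le Z(n)e^{\delta_NN^{d-1}}$$
for some $\delta_N\to0$, which we take to be at least $1/\log N$.

Let $t_1=\delta_N^{1/4}N^{-1/2}$. If $f_B'-n$ has no zero in $[-t_1,t_1]$, strong convexity gives
$$\log Z(B,n)\le\min_{|t|\le t_1}(f_B(t)-tn)\le f_B(0)-\sqrt{\delta_N}\,N^{d-1}/K .$$
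Such $B$ have total $P_n$-probability $o(1)$.

For every other $B$, choose $|t|\le t_1$ with $f_B'(t)=n$. Apply Chebyshev's inequality to the law of $|A|$ given $B(A)=B''$, tilted by $t$. It yields $v=g'(t)+O(N^{d/2})$ with $Z(B'',n+v)e^{t(n+v)}\ge N^{-d}e^{f_{B''}(t)}$. Therefore
$$\log\frac{Z(B'',n+v)}{Z(B,n)}\ge g(t)-tg'(t)-K|t|N^{d/2}-d\log N\ge g(0)-o(N^{d-2}).\tag{6}$$
The last inequality uses (5), $t=o(N^{-1/2})$ and $d\ge3$.

**Step 4: counting preimages.** Fix $O,e,v$ and $\lceil J\rceil$; there are polynomially many choices. A stretching creates no short contour and is injective. In that case, summing (6) proves the lemma.

In general, let $\Sigma\subset\partial B$ consist of the plaquettes within distance 3 of $\partial O$ and those whose image lies in a deleted contour. Then $|\Sigma|\le CJ+D$, and $B''$ determines $\partial B\setminus\Sigma$. Each component of $\Sigma$ either is a whole long contour, with at least $s\gg\log N$ plaquettes, or touches one of the at most $CJ$ plaquettes of $\partial B\setminus\Sigma$ within distance 4 of $\partial O$. So there are at most $C^{J+r}$ possible sets $\Sigma$ of size $r$. Hence the sum of $e^{-\beta D/2}$ over the preimages of a given $B''$ is at most $Ce^{CJ}$. Now sum (6), using (5). ∎

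**Proposition 3.2.** *For $|u|\le N^d/K$,*
$$|F(n+u)-F(n)|\le K(|u|/N+\log N).\tag{7}$$

*Proof.* By (2) and $L/N<1$, w.h.p. at least $N/K$ layers contain at least $N^{d-1}/K$ sites of $B$, and at least $N/K$ layers contain $o(N^{d-1})$ sites. The contributions of all horizontal planes to $J$ sum to at most $C|\partial B|$. So we can pick a layer of each kind whose bounding planes contribute at most $KN^{d-2}$. Duplicate either layer and delete the other. Since $E\le CJ$, Lemma 3.1 gives $v_\pm=v_\pm(n)\in[N^{d-1}/K,2N^{d-1}]$ with
$$F(n\pm v_\pm)\ge F(n)-KN^{d-2}.\tag{8}$$

Next, let $M$ be the number of even sites of $\Lambda$ with no plus neighbour, and let $k$ be the number of these that are plus. By finite energy, $k$ and $M-k$ are at least $N^d/K$ outside an event of $\mu$-probability $e^{-N^d/K}$. Some such pair $(M,k)$ therefore has $P_n$-probability at least $N^{-2d}/2$. Changing only the spins at these $M$ sites gives
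$$F(n+u)-F(n)\ge-2d\beta u+\log\binom M{k+u}-\log\binom Mk-K\log N .$$
The second differences of $j\mapsto\log\binom Mj$ are $O(N^{-d})$ in the relevant range. So for some real $\sigma(n)$ and all $|u|\le10N^{d-1}$,
$$F(n+u)\ge F(n)+\sigma(n)u-Ku^2/N^d-K\log N.\tag{9}$$

Let $n_0=n-3N^{d-1}$ and $n_1=n_0+v_+(n_0)$. Comparing (8) at $n_0$ with (9) from $n_1$ to $n_0$ gives $\sigma(n_1)\ge-K/N$. Adding (9) from $n$ to $n_1$ and from $n_1$ to $n$ gives $\sigma(n)\ge\sigma(n_1)-K/N$. The same argument with $v_-$ gives $\sigma(n)\le K/N$. Applying (9) in both directions now proves (7) for $|u|\le N^{d-1}$. The general case follows by adding such increments. ∎

## 4. Proof of Theorem 1

Call $H\subset\Lambda$ *removable* if $|\partial H\cap\partial A|\ge\frac34|\partial H|$. Flipping a removable set lowers $|\partial A|$ by at least $|\partial H|/2$ and changes $|A|$ by at most $|H|$. If $|H|\le\delta_0N^d$, then $|H|/N\le\delta_0^{1/d}|\partial H|$. So for small enough $\delta_0=\delta_0(d,\beta,\lambda)$, (7) gives
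$$P_n(H\text{ is removable})\le N^Ke^{-\beta|\partial H|/3}\qquad(|H|\le\delta_0N^d).\tag{10}$$
A union bound gives $K_1$ such that w.h.p. the following holds.

**(Q)** *There is no removable $H$ such that $|H|\le\delta_0N^d$, $|\partial H|\ge K_1\log N$, and $\partial H$ has at most two components.*

Assume (Q) and the conclusions of Lemma 2.1. Call a contour *large* if it has at least $K_1\log N$ plaquettes. By (Q), a large contour $\gamma$ has $|V(\gamma)|>\delta_0N^d$, and so has diameter of order $N$.

Fix a small $\delta>0$. Let $y\in A$ be adjacent to a plaquette of $\gamma$. For $r\le\delta N$, let $Q_r$ be the cube of radius $r$ around $y$, and let $U_r$ be the $*$-component of $y$ in $A\cap Q_r$. The plus sites adjacent to $\gamma$ are $*$-connected, so $U_r$ reaches the boundary of $Q_r$ and $|\partial\hat U_r|\ge r$.

A plaquette of $\partial\hat U_r\setminus\partial A$ must be an outward face of a site in $U_r\setminus Q_{r-1}$. Thus for $r\ge K_1\log N$, (Q) gives
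$$d\,(|U_r|-|U_{r-1}|)\ge\tfrac14|\partial\hat U_r|\ge\tfrac14|U_r|^{(d-1)/d}.$$
By concavity, $|U_r|^{1/d}-|U_{r-1}|^{1/d}\ge1/(4d^2)$. Hence
$$|U_r|\ge cr^d\qquad(2K_1\log N\le r\le\delta N).\tag{11}$$

Since $\rho\le\varepsilon$, (11) and (1) show that $Q_{\delta N}$ meets $\Omega$. The same argument for the minus sites shows that $Q_{\delta N+1}$ is not contained in $\Omega$. So every large contour lies in the $C\delta N$-neighbourhood of $\partial\Omega$.

For small $\delta$ this neighbourhood has volume less than $\delta_0N^d$. Its complement consists of a connected core and a connected exterior. For a large contour $\gamma$, the set $V(\gamma)$ avoids the exterior, so its volume forces it to contain the core. If there were two large contours $\gamma,\gamma'$, then $H=V(\gamma)\triangle V(\gamma')$ would violate (Q). There is at least one, because $B\neq\emptyset$. Call it $\Gamma$.

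Since $\Gamma$ separates the core from the exterior, every point of $\partial\Omega$ is within $K\delta N$ of $\Gamma$. As $\delta$ is arbitrary, Theorem 1 follows. ∎

From now on $d=3$. With high probability $B=V(\Gamma)$, and $B$ agrees with $\Omega$ outside an $o(N)$-neighbourhood of $\partial\Omega$. We round the centre of $\Omega$ to a lattice point, leaving at most $N^3$ possibilities, and use it as the origin in geometric statements. Put
$$h=4\beta/L,\qquad\omega=L^2/\beta^2,\qquad G_n(u)=\max_{0\le v\le u}\big(F(n-v)-F(n)\big).$$

## 5. The Wulff shape at low temperature

**Lemma 5.1.** *Let $\theta\ge4$ and fix a site $x_0$. Consider the $k$-element sets of sites or plaquettes which, together with $x_0$, lie within distance 3 of some connected set of at most $a$ plaquettes. There are at most $\exp(\theta k+Ce^{-\theta/3}a)$ of them.*

*Proof.* Represent the elements by their centres in $(\frac12\mathbb Z)^3$. Order them along a depth-first traversal of the connected set, starting from $x_0$. The doubled increments form $3k$ integers whose absolute values sum to at most $Ca$. For $\sigma\in(0,1]$, the number of such sequences is at most $e^{C\sigma a}(\sum_je^{-\sigma|j|})^{3k}\le e^{C\sigma a}(3/\sigma)^{3k}$. Take $\sigma=3e^{-\theta/3}$. ∎

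The next lemma gives the features of the picture in [M, CK] that we need, with error terms.

**Lemma 5.2.**

**(i)** *$|\tau_0-\beta|\le\varepsilon$, and $W\supset[-\beta+\varepsilon,\beta-\varepsilon]^2\times[-\beta/2,\beta/2]$.*

**(ii)** *On the top face $W\cap\{x_3=\tau_0\}$ we have $e^{|x_1|}+e^{|x_2|}\le e^{\beta+\varepsilon}$. The top face of $\kappa W$ has area at most $L^2-(1-\varepsilon)\omega/4$.*

**(iii)** *Let $R_0$ be the cube of radius $1/30$ around the point $(t,t,t)\in\partial W$, $t>0$. Then $R_0\subset(0,\beta-\frac1{30}]^3$. At points of $\partial W\cap R_0$, every outer unit normal has all coordinates at least an absolute constant $c_0>0$.*

*Proof.* We first bound $\tau$ from below. Splitting off the interface gives $Z_R^\nu/Z_R^-\le\sum_Ie^{-\beta|I|}$. Here $I$ runs over the interfaces in the cube, each of which is connected after adding $O(R)$ boundary plaquettes. An interface is determined by its horizontal plaquettes, by parity along columns. If it has $a$ plaquettes, $k$ of them horizontal, then
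$$k\ge(|\nu_3|-o(1))S_R,\qquad a-k\ge(|\nu_1|+|\nu_2|-o(1))S_R.$$
For $4\le\theta\le\beta/2$, Lemma 5.1 therefore gives $\tau(\nu)\ge(\beta-Ce^{-\theta/3})|\nu|_1-\theta|\nu_3|$. It follows that
$$(\beta-Ce^{-\theta/3})(1,1,1)-\theta e_3\in W.\tag{12}$$

For upper bounds, add to an interface $I$ the contours of any minus-boundary configuration that is minus within distance 2 of $I$. By the FKG inequality, $Z_R^\nu/Z_R^-\ge\sum_Ie^{-(\beta+\varepsilon)|I|}$. The flat interface gives $\tau_0\le\beta+\varepsilon$. Together with (12) for $\theta=\beta/3$ and the symmetries of $W$, this proves (i).

Now let $i,j\ge0$ be integers, $M=i+j\ge1$, and $\nu=(j,i,2M^2)$. Along each line $jx_1+ix_2=2M^2k$, $k\in\mathbb Z$, draw a dual lattice path made of blocks. Each block has $i$ steps $e_1$ and $j$ steps $-e_2$, in any order. These paths are disjoint. They are the level lines of a monotone surface within bounded distance of $\nu^\perp$, which can be joined to the boundary condition by $O(R)$ plaquettes. Each block accounts for base area $2M^2$, for $|\nu|_1$ plaquettes and for $\binom Mi$ choices. Hence
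$$\tau(j,i,2M^2)\le(\beta+\varepsilon)(M+2M^2)-\log\tbinom Mi.\tag{13}$$

For $x$ in the top face, (13) gives $\binom Mie^{j|x_1|+i|x_2|}\le e^{\beta M+C\varepsilon M^2}$. Sum over $i$, take $M$-th roots, and choose $M=\lceil\varepsilon^{-1/2}\rceil$. This proves the inequality in (ii). That inequality excludes the four corner squares $\{|x_1|,|x_2|\ge\beta-\frac12\}$, which gives the area bound.

Taking $i=j=1$ in (13) gives $10t\le10(\beta+\varepsilon)-\log2$, so $t\le\beta-\frac1{15}$. Also $t\ge\beta-C$ by (12). Let $\nu$ be an outer normal at $x\in\partial W\cap R_0$, with $|\nu|_1=1$. By symmetry its coordinates are nonnegative. Take an absolute constant $\theta\ge4$ with $Ce^{-\theta/3}\le\frac1{60}$ in (12). Then
$$\beta-\tfrac1{30}\ge x\cdot\nu\ge\beta-\tfrac1{60}-\theta\nu_3 .$$
So $\nu_3\ge1/(60\theta)$, and the same holds for the other coordinates. ∎

## 6. Two ways to add volume

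Let $R_1=\{|x_3|\le L/5\}$ and $R_2=\kappa R_0$. Call the plaquette between $y$ and $y+e_i$ *reversed* if $y\notin B$ and $y+e_i\in B$.

**Lemma 6.1.** *With high probability $\Gamma$ has at most $(1+\varepsilon)\frac85L^2$ plaquettes in $R_1$. In $R_2$ it has at most $C\kappa^2$ plaquettes, of which at most $C\kappa^2/\beta$ are reversed.*

*Proof.* Let $R$ be either region. Let $a$ and $k$ count all plaquettes, and the horizontal plaquettes, of $\partial B$ in $R$. Define $a^0,k^0$ in the same way for the set of sites $\Omega\cap\Lambda$.

The faces of $R$ meet $\partial\Omega$ in a set of zero area. So by Theorem 1, on all but $o(N^2)$ lattice lines, each crossing of $\partial\Omega$ in $R$ is matched by a crossing of $\partial B$ in $R$ with the same orientation. Hence $k-k^0\le a-a^0+o(N^2)$. For the same reason, $R_2$ contains at most $a-a^0+o(N^2)$ reversed plaquettes.

Flip $H=(B\triangle\Omega)\cap R\cap\Lambda$. This lowers $|\partial A|$ by at least $a-a^0-o(N^2)$. Since $|H|=o(N^3)$, the change in $F$ is $o(N^2)$ by (7).

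Given $\Omega$, the set $H$ is determined by the $k$ horizontal plaquettes and by the bottom layer of $B\cap R$. That layer has $e^{o(N^2)}$ possibilities. Also, $\Gamma\cap R$ becomes connected after adding $o(N^2)$ plaquettes on $\partial R$. Lemma 5.1 and a union bound therefore give, w.h.p. and for $\theta\in\{4,\beta/2\}$,
$$\beta(a-a^0)\le\theta k+Ce^{-\theta/3}a+o(N^2).$$

In $R_1$, Lemma 5.2(i) gives $k^0\le\varepsilon L^2$ and $a^0\le(1+\varepsilon)\frac85L^2$. Taking $\theta=\beta/2$ gives $a-a^0\le\varepsilon L^2$. In $R_2$ we have $a^0\le C\kappa^2$, and $\theta=4$ gives $a-a^0\le C\kappa^2/\beta$. ∎

**Lemma 6.2** (a layer at the equator). *For $n$ of type $\lambda$ there is $q$ with $|q-L^2|\le\varepsilon L^2$ and $F(n+q)\ge F(n)-hq-\varepsilon L$.*

*Proof.* Duplicate a layer with $|x_3|\le L/5-\sqrt N$, and delete an empty layer of $\Lambda$ at distance of order $N$ from $\Gamma$. This is a stretching, and $E$ is the number of vertical plaquettes in the duplicated layer. By Lemma 5.2(i), $|w-L^2|\le\varepsilon L^2$. By Lemma 6.1, averaging over the duplicated layer gives mean $E$ at most $4(1+\varepsilon)L$ and mean $J$ at most $CL$. So some choice has $\beta E+\varepsilon J\le4\beta L+\varepsilon L$. Apply Lemma 3.1. ∎

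**Lemma 6.3** (patches at a corner). *For $0\le u\le10L^2$,*
$$G_n(u)\le C(\sqrt u+hu)+K\log N.\tag{14}$$

*Proof.* Fix $\delta>0$ and let $\delta N\le\ell\le c\kappa$. Consider the sites $x$ in the concentric half-size copy of $R_2$ with $\ell\le\operatorname{dist}(x,\Omega)\le2\ell$. There are at least $c\kappa^2\ell$ of them. Shift by $e_3$ in the box $O=x+[-3\ell/c_0,0]^3$.

By Lemma 5.2(iii), the three faces of $O$ not containing $x$ lie at depth at least $\ell$ inside $\Omega$. So $B$ is full near them. Thus $w$ is the number of sites in the top layer of $O$ that are outside $B$, and $c\ell^2\le w\le C\ell^2$.

On every lattice line, exactly half of the plaquettes of the boundary of a finite set are reversed. So $E$ is twice the change in the number of reversed plaquettes. The reversed plaquettes of $B'$ off $\partial O$ correspond injectively to reversed plaquettes of $B$. A reversed plaquette of $B'$ on $\partial O$ has $y\in O$, $y-e_3\notin B$ and $y+e_i\in B$. Then one of the pairs $(y-e_3,y)$ and $(y,y+e_i)$ is reversed for $B$. Hence $E$ is at most $C$ times the number of reversed plaquettes of $B$ within distance 2 of $\partial O$.

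A given plaquette is at distance in $[r,r+1)$ from $\partial O$ for at most $C(\ell+r)^2$ choices of $x$. Averaging over $x$ with Lemma 6.1, we find a shift with $J\le C\ell$ and $E\le C\ell/\beta$. By Lemma 3.1, from any particle number of type $\lambda$ we can increase the number by some $v\in[c\ell^2,C\ell^2]$ while lowering $F$ by at most $C\ell$.

Start at $n-u$ and repeat this with $\ell=c\min(\kappa,\sqrt r)$, where $r$ is the remaining distance to $n$. Stop when $r\le C\delta^2N^2$. The steps with $r\ge\kappa^2$ cost at most $Cu/\kappa\le Chu$ in total. After them $r$ decreases geometrically, so the remaining steps cost at most $C\sqrt u$. By (7), the final remainder costs at most $K\delta\sqrt u+K\log N$. Choose $\delta\le1/K$. ∎

## 7. Removing the top layer

A *cap at level $z$* is a $*$-component $Y$ of $A\cap\{x_3\ge z\}$ that meets the layer $\{x_3=z\}$. Write
$$Y_0=Y\cap\{x_3=z\},\qquad Y_>=Y\setminus Y_0,\qquad a(Y)=|\partial\hat Y|.$$
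Then $|Y_0|\le a(Y)/2$ and $|\hat Y|\le a(Y)^{3/2}$.

A *circuit* is a simple closed path in the planar dual of the layer. It is *present* if every edge it crosses has its inner endpoint in $A$ and its outer endpoint outside $A$. The outer boundaries of the nearest-neighbour components of $Y_0$ are edge-disjoint present circuits. We call them the circuits of $Y$.

**Lemma 7.1** (reflection inequality). *Fix $z$, $u\ge0$, and a family $\mathcal G$ of edge-disjoint circuits in layer $z$, of total length $|\mathcal G|$. Consider the event that all these circuits are present and that the caps containing their inner endpoints satisfy $\sum_Y(|Y_0|+2|Y_>|)\le u$. Its $P_n$-probability is at most*
$$(u+1)\exp\big(-\beta|\mathcal G|+G_n(u)\big).$$

*Proof.* Let $\vartheta$ be the reflection in $\{x_3=z\}$. Work in a $\vartheta$-symmetric box containing $\Lambda$ and its neighbours. Let $S$ be the set of sites $x$ such that $x$ and $\vartheta x$ have the same spin. It contains layer $z$.

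Edges form $\vartheta$-orbits $o$ of size 1 or 2. Call an orbit *internal* if all its endpoints are in $S$. Given $A$, independently declare each internal orbit with equal endpoint spins open with probability $1-e^{-\beta|o|}$. All other orbits are closed.

Flip the spins of all open clusters that contain an inner endpoint of $\mathcal G$, and keep the open orbits. The flipped set is symmetric and contained in $S$, so $S$ is unchanged. The map is injective. It also preserves the joint weight:

- An internal orbit has weight $1-e^{-\beta|o|}$ if open, and $e^{-\beta|o|}$ if closed, whether or not its spins agree.
- An orbit of edges with exactly one endpoint in $S$ always contains exactly one disagreeing edge.
- All other orbits are unaffected.

On the event in question, the flipped clusters consist of plus spins. Folding paths by $\vartheta$ shows that their upper halves lie in the specified caps. So the new configuration is a subset of $\Lambda$ with $n-v$ particles, for some $0\le v\le u$.

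In the new configuration every edge crossed by $\mathcal G$ has two minus endpoints and is closed. Given the new spins, this has probability $e^{-\beta|\mathcal G|}$. Sum over $v$. ∎

To use this inequality we must control the volume of the excitations above a layer. We attach to each cap a *certificate* showing that it is unlikely.

Let $a=a(Y)$. Call $Y$ *thin* if $|Y_0|\le a/4$. In that case $\hat Y$ is removable. Its certificate is the set $\hat Y$, of *size* $\ell=a$.

Otherwise call $Y$ *fat*, and let $k(p)$ be the number of its circuits of length at least $p$. A component of $Y_0$ whose circuit has length $p$ has at most $\min(p^2,a)$ sites. Therefore $\sum_{p\le\lceil\sqrt a\rceil}pk(p)\ge a/8$. It follows that some $p$ satisfies
$$pk(p)\ge\tfrac1{40}\big(a/p^2+\sqrt a\big).\tag{15}$$
The certificate is the family of these $k(p)$ circuits, and its size $\ell$ is their total length.

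In both cases $\ell\ge\sqrt a/40$. Moreover, *given $a$ and one site of $Y_0$, there are at most $e^{C\ell}$ possible certificates of size $\ell$*. For thin caps this holds because $\partial\hat Y$ is connected. For fat caps, fix $p$ and $k=k(p)$, and choose an inner endpoint of each circuit. These sites are adjacent to $\partial\hat Y$, and $a\le40kp^3$ by (15). Lemma 5.1 with $\theta=4+9\log p$ leaves at most $e^{Ckp}\le e^{C\ell}$ choices for them. There are then at most $C^\ell$ choices for the circuits.

Consequently, given $a$ and a base site,
$$\sum_{\text{certificates}}e^{-\beta\ell/3}\le e^{-\beta\sqrt a/200}.\tag{16}$$

Call a cap *small* if $a(Y)\le K_2\log^2N$. The constant $K_2$ is chosen in Lemma 7.3.

**Lemma 7.2.** *With high probability the following holds for every $z$ and every connected set $\Sigma$ of plaquettes. The small caps at level $z$ that have a base site within distance 3 of $\Sigma$ have total volume at most $\varepsilon|\Sigma|+\log^7N$.*

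*Proof.* We may assume $|\Sigma|\le N^4$. Fix $z$, $|\Sigma|$, $a\le K_2\log^2N$ and $k$. Suppose there are $k$ such caps with $a(Y)=a$, all thin or all fat.

Given certificates of total size $\ell\ge k$, this has probability at most $N^Ke^{-\beta\ell/3}$. For thin caps, apply (10) to the union of the sets $\hat Y$, which are pairwise disjoint and non-adjacent. For fat caps, use Lemma 7.1 with $u=2ka^{3/2}$, together with (7).

Count one base site per cap by Lemma 5.1 with $\theta=\beta\sqrt a/400$, and sum over certificates by (16). The total probability is at most
$$N^K\exp\big(Ce^{-\theta/3}|\Sigma|-\theta k\big).$$
Hence w.h.p. $k\le Ce^{-c\beta\sqrt a}|\Sigma|+K\log N$ for all values of the parameters. Multiply by $a^{3/2}$ and sum over $a$. ∎

Let $\mathcal A$ be the $*$-component of $A$ containing the plus sites adjacent to $\Gamma$. Its outer boundary $\partial\hat{\mathcal A}$ is connected and large, so it is contained in $\Gamma$. Thus $\mathcal A$ lies within $o(N)$ of $\Omega$. Every other $*$-component of $A$ has volume $O(\log^{3/2}N)$. So every cap that is not small lies in $\mathcal A$.

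Let $z^*$ be the highest level with a cap that is not small, and let $Y^*$ be such a cap. It exists because $\mathcal A$ has height of order $N$. The part of $\mathcal A$ above layer $z^*$ is a union of small caps at level $z^*+1$. Hence $z^*$ is within $K\log^2N$ of the top of $\mathcal A$, and layer $z^*$ of $\mathcal A$ lies within $o(N)$ of the top face of $\Omega$.

Put $y=|Y^*_0|$. Apply Lemma 5.2(ii), and Lemma 7.2 with $\Sigma$ a horizontal square. With high probability,
$$y\le|\mathcal A\cap\{x_3=z^*\}|\le L^2-\omega/5,\qquad|\mathcal A\cap\{x_3>z^*\}|\le\varepsilon L^2.\tag{17}$$

**Lemma 7.3.** *If $K_2$ is large enough, then $y\ge cL^2$ w.h.p.*

*Proof.* Let $a=a(Y^*)$. Since $|\hat Y^*|\le KN^2\log^2N$, (Q) shows that $Y^*$ is fat. So $a\le4y\le4L^2$.

Lemma 7.2 with $\Sigma=\partial\hat Y^*$ gives $|Y^*_>|\le\varepsilon a+\log^7N$. Hence $|Y^*_0|+2|Y^*_>|\le a+2\log^7N$. By Lemma 7.1 and (16), w.h.p.
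$$\beta\sqrt a/200\le G_n(a+2\log^7N)+K\log N,$$
with $K$ independent of $K_2$.

If $a\le N$, the right side is at most $K\log N$ by (7). This contradicts $a>K_2\log^2N$ when $K_2$ is large. So $a>N$. Now (14) gives $\beta\sqrt a/200\le C\sqrt a+C\beta a/L$, and hence $a\ge cL^2$. ∎

**Proposition 7.4.** *With high probability,*
$$G_n(y+\varepsilon L^2)\ge h\Big[y-\varepsilon L^2+c\,(L^2-y-C\omega)_+\Big].\tag{18}$$

*Proof.* Fix $\Omega$, $z^*$ and $y$; there are polynomially many choices. By (17), Lemma 7.1 applies to any family of circuits of $Y^*$ with $u=y+\varepsilon L^2$. By (7), $G_n(u)\le KN$.

*Short circuits.* The probability that $Y^*$ has $k$ circuits of length $p$ is at most $e^{KN}(L^2e^{-\beta p/2})^k/k!$. So w.h.p. there are at most $3L^2e^{-\beta p/2}+KN$ of them, for every $p$. The circuits of length at most $N^{1/4}$ therefore enclose total area at most $\varepsilon L^2+KN^{7/4}$. The family $\mathcal G$ of the remaining circuits encloses at least $y-\varepsilon L^2$ sites, and $|\mathcal G|\ge4\sqrt{y-\varepsilon L^2}$.

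*A weighted count of long circuits.* The circuits lie in an $o(N)$-neighbourhood $\mathcal D\subset\mathbb R^2$ of the top face of $\Omega$. Suppose that $b>0$ and a vector field $\zeta$ with Lipschitz constant $O(1/N)$ satisfy
$$\sum_{\nu=\pm e_1,\pm e_2}e^{-b+\zeta(x)\cdot\nu}\le1-1/K\qquad(x\in\mathcal D).\tag{19}$$
Let $\Phi(\mathcal G)$ be the total outward flux of $\zeta$ through the circuits. Trace a circuit counterclockwise, one step at a time. By (19), the sum of $e^{-bp+\Phi(\gamma)}$ over circuits $\gamma$ of length $p$ in $\mathcal D$ is at most $CN^2(1-1/K+o(1))^p$. Hence
$$\sum_{\mathcal G}e^{-b|\mathcal G|+\Phi(\mathcal G)}\le2,\tag{20}$$
where the sum is over families of circuits in $\mathcal D$ longer than $N^{1/4}$. We use two fields.

*First field.* Take $b=\beta$ and $\zeta(x)=(1-\varepsilon')x/\kappa$. Here $\varepsilon'=\varepsilon+e^{-\beta/2}$, with $\varepsilon$ from Lemma 5.2(ii). By that lemma and concavity, the sum in (19) is at most
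$$e^{-\beta}\big(2^{\varepsilon'}e^{(1-\varepsilon')(\beta+\varepsilon)}+2\big)+o(1),$$
which is bounded away from 1. Also $\operatorname{div}\zeta\ge(1-\varepsilon)h$. By the divergence theorem and (20), the sum of $e^{-\beta|\mathcal G|}$ over the possible families is at most
$$\exp(-hy+\varepsilon L).\tag{21}$$

*Second field.* Take $b=\beta/2$. Put $t_i=2x_i/L$ and $\alpha_i=\min(1,e^{-b(1-|t_i|)})$, and let
$$\zeta=\big(t_1(b-\beta^{-1}-4\alpha_2),\ t_2(b-\beta^{-1}-4\alpha_1)\big).$$
If $|t_1|\ge\frac12$, then $e^{-b+|\zeta_1|}\le e^{-1/(2\beta)}\alpha_1e^{-2\alpha_2}+o(1)$. Otherwise $e^{-b+|\zeta_1|}\le e^{-\beta/4}$. The same holds with the indices exchanged. Since
$$\alpha_1e^{-2\alpha_2}+\alpha_2e^{-2\alpha_1}\le\alpha_1+\alpha_2-\alpha_1\alpha_2\le1,$$
condition (19) holds.

Moreover $0\le\operatorname{div}\zeta\le h/2$ and $\int_{\mathcal D}(h/2-\operatorname{div}\zeta)\le CL/\beta$. Thus $\Phi(\mathcal G)\ge hy/2-CL/\beta$. Use (20) for half of $\beta|\mathcal G|$, and the lower bound on $|\mathcal G|$ for the other half. The sum of $e^{-\beta|\mathcal G|}$ is at most
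$$\exp\big(-hy/2-2\beta\sqrt y+CL/\beta\big)\le\exp\big(-hy-ch(L^2-y)+Ch\omega\big).\tag{22}$$
Here we used $cL^2\le y\le L^2$ and $h\omega=4L/\beta$.

Combining (21) and (22) with Lemma 7.1 and a union bound gives (18). ∎

## 8. Proof of Theorem 2

It remains to prove a sharp upper bound on $G_n$. This step rules out the zero-temperature monolayer. Put $h_+=(1+\beta^{-2})h$.

**Proposition 8.1.** *For every $n$ of type $\lambda$ and $0\le u\le2L^2$,*
$$G_n(u)\le h(u+C\omega).$$

*Proof.* By Lemma 2.1, the macroscopic slope of $-F$ at $n$ is
$$\frac{\psi'(\lambda)}{m^*N}=\frac{4\tau_0}{m^*L}\le(1+\varepsilon)h<h_+.$$
Choose $\delta>0$ so small that this slope stays below $h_+$ on $[n-\delta N^3,n]$. Let $m$ maximize $F(m)+h_+m$ over the integers in that interval. Lemma 2.1 gives $n-m=o(N^3)$. So $m$ has type $\lambda$, and by maximality
$$F(m-v)-F(m)\le h_+v\le h(v+2\omega)\qquad(0\le v\le2L^2).$$

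Apply (17) and (18) under $P_m$. They yield integers $y\le L^2-\omega/5$ and $0\le v\le y+\varepsilon L^2$ with
$$h\big[y-\varepsilon L^2+c(L^2-y-C\omega)_+\big]\le F(m-v)-F(m)\le h(v+2\omega).$$
Comparing the two ends gives first $L^2-y\le C\omega$, and then $v\ge y-3\omega$. Thus
$$L^2-C\omega\le v\le L^2-\omega/6,\qquad F(m-v)\ge F(m)+hv-\varepsilon L.$$

Now apply Lemma 6.2 at $m-v$, and set $m'=m-v+q$. Then
$$\omega/7\le m'-m\le C\omega,\qquad F(m')\ge F(m)-h(m'-m)-\varepsilon L.$$
Consequently,
$$\big(F(m')+h_+m'\big)-\big(F(m)+h_+m\big)\ge\frac{h\omega}{7\beta^2}-\varepsilon L=\Big(\frac4{7\beta^3}-\varepsilon\Big)L>0.$$
Maximality of $m$ forces $m'>n$. Therefore $n-m\le C\omega$.

Since $\sqrt\omega=h\omega/4$, Lemma 6.3 now gives $F(m)\le F(n)+Ch\omega$. Finally, for $0\le u\le2L^2$, maximality gives
$$F(n-u)\le F(m)+h_+(m-n+u)\le F(n)+h(u+C\omega).\qquad∎$$

Insert Proposition 8.1 into (18). With high probability $(L^2-y-C\omega)_+\le C\omega$, so
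$$y\ge L^2-C\omega.$$

Let $\Pi=\{x_3=z^*+\frac12\}$. If a site of $Y^*_0$ has no site of $\mathcal A$ above it, then its top plaquette lies in $\partial\hat{\mathcal A}\subset\Gamma$. By (17), there are at least $y-\varepsilon L^2$ such sites. Conversely, each plaquette of $\Gamma$ in $\Pi$ is a face of a site of $\mathcal A$ in layer $z^*$ or $z^*+1$. By (17), there are at most $L^2-\omega/6$ of these. This proves (a).

Each plaquette of $\Gamma$ with points above $\Pi$ is a face of a site of $\mathcal A\cap\{x_3>z^*\}$. So (17) gives the bound on the total area in (b). Each component lies on the boundary of a single small cap, and a small cap has volume at most $K\log^3N$. This gives the bound on the components.

For the height, take a highest site of $\mathcal A$, at height $z^*+r+1$. It is adjacent to $\Gamma$. If $r\ge2K_1\log N$, the set $U_r$ around it is contained in a small cap. Then (11) gives $cr^3\le K\log^3N$, so $r\le K\log N$. This proves (b) for $e=e_3$. The other five directions follow by symmetry. ∎

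## References

[B] T. Bodineau, The Wulff construction in three and more dimensions, *Comm. Math. Phys.* 207 (1999).

[BI] T. Bodineau, D. Ioffe, Stability of interfaces and stochastic dynamics in the regime of partial wetting, *Ann. Henri Poincaré* 5 (2004).

[BIV] T. Bodineau, D. Ioffe, Y. Velenik, Rigorous probabilistic analysis of equilibrium crystal shapes, *J. Math. Phys.* 41 (2000).

[BSS] T. Bodineau, R. H. Schonmann, S. Shlosman, 3D crystal: how flat its flat facets are?, *Comm. Math. Phys.* 255 (2005).

[CK] R. Cerf, R. Kenyon, The low-temperature expansion of the Wulff crystal in the 3D Ising model, *Comm. Math. Phys.* 222 (2001).

[CP] R. Cerf, Á. Pisztora, On the Wulff crystal in the Ising model, *Ann. Probab.* 28 (2000).

[D] R. L. Dobrushin, The Gibbs state that describes the coexistence of phases for a three-dimensional Ising model, *Teor. Veroyatnost. i Primenen.* 17 (1972).

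[DKS] R. Dobrushin, R. Kotecký, S. Shlosman, *Wulff Construction: A Global Shape from Local Interaction*, AMS, 1992.

[ES] R. G. Edwards, A. D. Sokal, Generalization of the Fortuin–Kasteleyn–Swendsen–Wang representation and Monte Carlo algorithm, *Phys. Rev. D* 38 (1988).

[FS] P. L. Ferrari, S. Shlosman, The Airy$_2$ process and the 3D Ising model, *J. Phys. A* 56 (2023).

[GL] R. Gheissari, E. Lubetzky, Maximum and shape of interfaces in 3D Ising crystals, *Comm. Pure Appl. Math.* 75 (2022).

[ISc] D. Ioffe, R. H. Schonmann, Dobrushin–Kotecký–Shlosman theorem up to the critical temperature, *Comm. Math. Phys.* 199 (1998).

[ISh] D. Ioffe, S. Shlosman, Formation of facets for an effective model of crystal growth, arXiv:1704.06760.

[IV] D. Ioffe, Y. Velenik, Low-temperature interfaces: prewetting, layering, faceting and Ferrari–Spohn diffusions, arXiv:1611.00658.

[KP] R. Kotecký, D. Preiss, Cluster expansion for abstract polymer models, *Comm. Math. Phys.* 103 (1986).

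[LL] B. Laslier, E. Lubetzky, GFF for 3D Ising interfaces in three moves of Tetris, arXiv:2611.16943.

[M] S. Miracle-Solé, Surface tension, step free energy, and facets in the equilibrium crystal, *J. Stat. Phys.* 79 (1995).

[S] S. Shlosman, Wulff construction in statistical mechanics and in combinatorics, arXiv:math-ph/0010039.

[Sh] S. Sheffield, Random surfaces, *Astérisque* 304 (2005).

[vB] H. van Beijeren, Interface sharpness in the Ising system, *Comm. Math. Phys.* 40 (1975).
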